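\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\sD}{\mathsf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\av}[1]{\langle #1\rangle}
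\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Inhomogeneous Conformal Field Theory\\ as the Scaling Limit of an Interacting Spin Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spin-$\frac12$ $XXZ$ chain with smoothly modulated exchange couplings converges to conformal field theory (CFT) with a position-dependent velocity $v(x)$, both in and out of equilibrium. The result holds for every anisotropy $0<\Delta\le1$, including the Heisenberg antiferromagnet, and neither the interaction nor the modulation needs to be small. We obtain (i) the complete low-energy spectrum, with the Schwarzian term in the ground-state energy, (ii) multi-time correlation functions in states with temperature and chemical-potential profiles, and (iii) the densities and currents of heat and charge in the infinite chain. The modulated chain has no known exact solution. We control it by a lattice analogue of the quantum energy inequality of CFT, derived from reflection positivity, and by operator estimates for the transfer matrices of the uniform chain.
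\end{abstract}

\section{Introduction}\label{Sec:Intro}

A gapless quantum chain whose couplings vary slowly in space is expected to behave, at low energies, like a conformal field theory (CFT) in which the velocity depends on position. This idea is behind work on sine-square deformations \cite{Kat,WRL}, curved light cones \cite{DSC,Ste}, and driven critical systems on quantum processors \cite{MLM}.

The continuum side is well understood. Building on \cite{LLMM,GLM}, Moosavi \cite{Moo} solved the theory with Hamiltonian $H$ and initial state $\ee^{-G}/\Tr\ee^{-G}$, where
\begin{equation}\label{HG}
H=\int\dd x\,v(x)[T_++T_-],\qquad
G=\int\dd x\,\beta(x)\bigl\{v(x)[T_++T_-]-\mu(x)[J_++J_-]\bigr\}.
\end{equation}
Here $T_\pm$ and $J_\pm$ are the chiral parts of the energy-momentum tensor and of a $\mathrm U(1)$ current. A characteristic feature of the solution is that Schwarzian derivatives contribute to the energy density and the heat current.

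The link to microscopic models is heuristic in these works. The main example in \cite{Moo} is the $XXZ$ chain
\begin{equation}\label{chain}
H_\eps=\frac1\eps\sum_jJ_jh_j,\qquad
h_j=S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}-e,\qquad
J_j=\frac{v(\eps j+\eps/2)}{v_F},
\end{equation}
where $\eps$ is the lattice spacing, and $e$ and $v_F$ are the ground-state energy per site and the velocity of the uniform chain. In this paper, we prove that \eqref{HG} is the scaling limit of \eqref{chain} for $0<\Delta\le1$, when temperatures and magnetic fields are of order $\eps$ in lattice units.

To our knowledge, no such result is available for an interacting chain. For free fermions, Zini and Wang \cite{ZiWa} and Osborne and Stottmeister \cite{OsSt} proved that Fourier modes of the energy density converge to Virasoro generators, as proposed by Koo and Saleur \cite{KoSa}. For weakly interacting fermions, Porta, Scola, and Singh \cite{PSS} computed the real-time response to small, slowly varying perturbations. For the uniform $XXZ$ chain, Kozlowski \cite{Koz} derived finite-size expansions for a class of Bethe states. The height function of the uniform six-vertex model was recently shown to converge to the Gaussian free field \cite{DKLM,OAI,ADHLM}. The CFT heat current of Bernard and Doyon \cite{BeDo} has been found in the uniform chain numerically \cite{KIM} and from generalized hydrodynamics \cite{BePi}.

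\subsection{A lattice energy inequality}

The modulation is a perturbation of norm $\eps^{-2}$ per unit length, while the level spacing of interest is of order one. Convergence of the energy density on the low-lying states of the uniform chain therefore does not determine the spectrum or the Gibbs states of \eqref{chain}. One must also exclude that highly excited states of the uniform chain become low-lying ones of the modulated chain. We do this with the inequality
\begin{equation}\label{QEIintro}
\sum_{j=1}^N\sqrt{u_ju_{j+1}}\,h_j\ \ge\ -\frac{|e|}2\sum_{j=1}^N\bigl(\sqrt{u_{j+1}}-\sqrt{u_j}\bigr)^2-\frac C{N^2}\sum_{j=1}^Nu_j ,
\end{equation}
valid for arbitrary $u_j\ge0$ on a ring with an even number $N$ of sites. It has the same form as the quantum energy inequality of Flanagan \cite{Fla} and of Fewster and Hollands \cite{FeHo}. Its proof is a chessboard estimate in the sense of \cite{DLS,FILS}, with the couplings distributed over the sites rather than the bonds. (Reflection positivity was applied to non-uniform Heisenberg rings in \cite{LiNa}.) The same representation bounds partition functions and lets us exchange the scaling limit with the thermodynamic limit.

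We also need the scaling limit of the uniform chain in a strong form: the complete low-energy spectrum, and norm convergence of the energy density on low-energy vectors. The answer has long been predicted \cite{LuPe,Hal,KoSa}, but we know of no published proof and therefore include one. It makes no hypothesis about Bethe roots.

\subsection{Summary of results}

The limit is the compactified free boson, with central charge one and Luttinger parameter $K=\pi/(2\pi-2\arccos\Delta)$. We prove the following as $\eps\to0$:
\begin{enumerate}
\item[(i)] On a ring, every eigenvalue of $H_\eps$ converges to the corresponding eigenvalue of $H$. No subtraction beyond $e$ is needed, so the conformal anomaly is visible in the lattice ground-state energy.
\item[(ii)] On a ring and on the infinite chain, all multi-time correlation functions of exponentials of the smeared energy and spin densities converge to those of \eqref{HG}.
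\item[(iii)] On the infinite chain, the densities and time-integrated currents of heat and charge converge to the formulas of \cite{Moo}, including the Schwarzian terms.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{Sec:Pre} fixes notation and recalls the continuum results. The two main theorems are stated in Sect.~\ref{Sec:Main}, applied in Sect.~\ref{Sec:App}, and proved in Sect.~\ref{Sec:Tools}. Section~\ref{Sec:Conc} lists what remains open. The uniform chain is treated in Appendices~\ref{App:A} and~\ref{App:B}.

\section{Prerequisites}\label{Sec:Pre}

Write $\Delta=\cos\pi\nu$ with $0\le\nu<\frac12$, and set
\begin{equation}\label{constants}
v_F=\frac{\sin\pi\nu}{2\nu},\quad K=\frac1{2-2\nu},\quad
e=\frac\Delta4-v_F\int_0^\infty\dd k\,\kappa(k),\quad
\kappa(k)=1-\tanh\frac{\pi k}2\coth\frac{\pi k}{2\nu}.
\end{equation}
At $\nu=0$, all formulas are understood as limits. The expression for $e$ is that of \cite{YaYa}. The letters $c$ and $C$ denote positive constants that may change from line to line. Test functions are real and smooth unless stated otherwise.

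\subsection{The free boson}

On a circle of length $L$, let $\cH=\bigoplus_{q,w\in\mathbb Z}\mathcal F_{q,w}$. Here $\mathcal F_{q,w}$ is the Fock representation of two commuting current algebras,
\[
[J^\pm_n,J^\pm_m]=Kn\delta_{n+m,0},\qquad J_0^\pm=\tfrac q2\pm Kw,\qquad
L_n^\pm=\frac1{2K}\sum_m{:}J^\pm_{n-m}J^\pm_m{:}\,.
\]
The fields are $J_\pm(x)=L^{-1}\sum_n\ee^{\pm2\pi\ii nx/L}J_n^\pm$ and $T_\pm(x)=2\pi L^{-2}\sum_n\ee^{\pm2\pi\ii nx/L}(L_n^\pm-\delta_{n,0}/24)$. The operators
\[
A(f,g)=\int\dd x\,\bigl\{f(x)[T_++T_-]+g(x)[J_++J_-]\bigr\}
\]
are essentially self-adjoint on the space $\cD$ of finite-energy vectors. For smooth profiles $v>0$, $\beta>0$, and $\mu$, we have $H=A(v,0)$ and $G=A(\beta v,-\beta\mu)$. We write $A(f,g;t)=\ee^{\ii Ht}A(f,g)\ee^{-\ii Ht}$ and $\av{\cdot}=\Tr[\ee^{-G}(\cdot)]/\Tr\ee^{-G}$.

We use two facts from \cite[Sect.~5.3]{Moo}. First, $H$ is unitarily equivalent to
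\begin{equation}\label{flat}
A(v_0,0)-\frac1{24\pi}\int\dd x\,\frac{v'(x)^2}{v(x)},\qquad \frac1{v_0}=\frac1L\int\frac{\dd x}{v(x)} .
\end{equation}
Second, $G$ is unitarily equivalent, up to an additive constant, to the same operator with constant profiles. Evaluating that constant and using Poisson summation gives
\begin{equation}\label{logZ}
\log\Tr\ee^{-G}=\int\frac{\dd x}{v\beta}\Bigl[\frac\pi6+\frac{K(\beta\mu)^2}{2\pi}+\frac{[(v\beta)']^2}{24\pi}\Bigr]+O(\ee^{-cL})
\end{equation}
as $L\to\infty$, provided that $v\beta$, $1/v\beta$, and $\beta\mu$ stay bounded.

\subsection{The spin chain}

Put $x_j=\eps j$ and
\[
A_\eps(f,g)=\frac1{\eps v_F}\sum_jf(x_j+\eps/2)\,h_j+\sum_jg(x_j)\,S^z_j .
\]
Then $H_\eps=A_\eps(v,0)$. We define $G_\eps=A_\eps(\beta v,-\beta\mu)$ and $A_\eps(f,g;t)=\ee^{\ii H_\eps t}A_\eps(f,g)\ee^{-\ii H_\eps t}$. On a ring of length $L$, we take $\eps=L/N$ with $N$ even, and $\av{\cdot}_\eps$ denotes the state $\ee^{-G_\eps}/\Tr\ee^{-G_\eps}$.

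On the line, we assume that the profiles are constant near $-\infty$ and near $+\infty$, with values that may differ, and for convenience that $1/\eps$ is an even integer. The interaction $G_\eps$ has a unique Gibbs state $\av{\cdot}^\infty_\eps$ \cite{Ara}. It is the limit as $k\to\infty$ of the states on the following rings. Fix an integer $\ell$ such that the profiles are constant on each side of $[1-\ell,\ell-1]$. Close up $[-\ell-k,\ell+k]$ by a unit interval on which the profiles return smoothly from their right to their left values, and near whose ends they are constant. We write $\av{\cdot}^\infty$ for the limit of the CFT expectations on the same rings.

\subsection{Limits of Hilbert spaces}

Given a free ultrafilter on the even integers $N$, bounded sequences $\psi_N\in(\mathbb C^2)^{\otimes N}$, modulo those with $\lim\|\psi_N\|=0$, form a Hilbert space, the ultraproduct. We denote the class of a sequence by $[\psi_N]$. A sequence of numbers converges in the usual sense if it has the same limit along every free ultrafilter.

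Let $B_N$ be self-adjoint matrices and $B$ a self-adjoint operator in a closed subspace of the ultraproduct. Suppose that every $\psi$ in a core for $B$ has a representative with $[B_N\psi_N]=B\psi$. Then
\begin{equation}\label{funcalc}
[F(B_N)\psi_N]=F(B)[\psi_N]
\end{equation}
for all $[\psi_N]$ in that subspace and all bounded continuous $F$. Indeed, this holds for $F(x)=(x\pm\ii)^{-1}$ on a dense set, and it extends as in the usual theory of strong resolvent convergence.

\section{Scaling limit}\label{Sec:Main}

\begin{theorem}[Finite volume]\label{Thm:ring}
Let $0<\Delta\le1$, and let $v>0$, $\beta>0$, and $\mu$ be smooth on a circle of length $L$. The following hold as $\eps=L/N\to0$ with $N$ even.
\begin{enumerate}
\item[(a)] If $f>0$, then for every $i$ the $i$th lowest eigenvalue of $A_\eps(f,g)$, counted with multiplicity, converges to that of $A(f,g)$. Moreover, $\Tr\ee^{-G_\eps}\to\Tr\ee^{-G}$.
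\item[(b)] For all test functions and all real times,
\begin{equation}\label{multi}
\bigl\langle\ee^{\ii A_\eps(f_1,g_1;t_1)}\cdots\ee^{\ii A_\eps(f_n,g_n;t_n)}\bigr\rangle_\eps
\to\bigl\langle\ee^{\ii A(f_1,g_1;t_1)}\cdots\ee^{\ii A(f_n,g_n;t_n)}\bigr\rangle
\end{equation}
and
\begin{equation}\label{one}
\av{A_\eps(f,g;t)}_\eps\to\av{A(f,g;t)} .
\end{equation}
\end{enumerate}
Part (b) also holds if the initial states are the ground states of $A_\eps(f_0,0)$ and $A(f_0,0)$ for any $f_0>0$.
\end{theorem}

\begin{theorem}[Infinite volume]\label{Thm:line}
Let $0<\Delta\le1$, and let $v>0$, $\beta>0$, and $\mu$ be smooth on $\mathbb R$ and constant near $\pm\infty$. Then \eqref{multi} and \eqref{one} hold for $\av{\cdot}^\infty_\eps$ and $\av{\cdot}^\infty$ and all compactly supported test functions. On the rings of Sect.~\ref{Sec:Pre}, the same limits are obtained when $\eps\to0$ and $k\to\infty$ in any manner.
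\end{theorem}

The last statement covers the mesoscopic regime, in which the profiles vary on a scale far above the lattice spacing and far below the system size. Since every $f_i$ in \eqref{multi} may itself be a velocity profile times a duration, Theorem~\ref{Thm:ring} also covers any finite sequence of quenches between modulated chains.

\section{Applications}\label{Sec:App}

\subsection{Spectrum and ground-state energy}

Theorem~\ref{Thm:ring}(a) and \eqref{flat} give the following.

\begin{corollary}
On a ring, the eigenvalues of \eqref{chain} converge, with multiplicities, to
\[
\frac{2\pi v_0}L\Bigl(\frac{q^2}{4K}+Kw^2+|\lambda_+|+|\lambda_-|-\frac1{12}\Bigr)-\frac1{24\pi}\int\dd x\,\frac{v'(x)^2}{v(x)},
\]
where $q,w\in\mathbb Z$ and $\lambda_\pm$ are integer partitions.
\end{corollary}

Thus the limiting gaps depend on the couplings only through their harmonic mean. The gradient term in the ground-state energy is exactly the anomaly, with no lattice correction.

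\subsection{Densities and currents}

On the infinite chain, the smeared densities are $\cE_\eps(f)=A_\eps(vf,0)$ and $\rho_\eps(f)=A_\eps(0,f)$. The currents in their continuity equations are
\[
\cJ_\eps(f)=\frac1\eps\sum_jf(x_j)J_{j-1}J_j\,\ii[h_{j-1},h_j],\qquad
j_\eps(f)=\sum_jf(x_j+\eps/2)J_j\,\ii[h_j,S^z_{j+1}] .
\]
Define $\tilde x^\pm$ by $\int_x^{\tilde x^\pm}\dd x'/v(x')=\pm t$. The corresponding expectations in $\av{\cdot}^\infty$ are \cite[Sect.~4.1]{Moo}
\begin{equation}\label{formulas}
\begin{aligned}
\cE(x,t)&=\frac{F(\tilde x^-)+F(\tilde x^+)}{2v(x)}+\frac1{12\pi}\Bigl[v''(x)-\frac{v'(x)^2}{2v(x)}\Bigr],&
\cJ(x,t)&=\frac{F(\tilde x^-)-F(\tilde x^+)}2,\\
\rho(x,t)&=\frac{K[\mu(\tilde x^-)+\mu(\tilde x^+)]}{2\pi v(x)},&
j(x,t)&=\frac{K[\mu(\tilde x^-)-\mu(\tilde x^+)]}{2\pi},
\end{aligned}
\end{equation}
where
\[
F=\frac\pi{6\beta^2}+\frac{K\mu^2}{2\pi}+\frac{v^2}{12\pi}\Bigl[\frac{\beta''}\beta-\frac12\Bigl(\frac{\beta'}\beta\Bigr)^2+\frac{v'\beta'}{v\beta}\Bigr].
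\]

\begin{corollary}\label{Cor:currents}
For compactly supported $f$ and every $t$,
\[
\av{\cE_\eps(f;t)}_\eps^\infty\to\int\dd x\,f(x)\cE(x,t),\qquad
\int_0^t\dd s\,\av{\cJ_\eps(f;s)}^\infty_\eps\to\int_0^t\dd s\int\dd x\,f(x)\cJ(x,s),
\]
and likewise for $\rho_\eps$ and $j_\eps$.
\end{corollary}

\begin{proof}
For the densities, this is Theorem~\ref{Thm:line}. For the currents, first let $f$ be supported far to the right, where $H_\eps$ is a linear combination of $G_\eps$ and the total spin. By the Lieb-Robinson bound \cite{LiRo} and the stationarity of the state under $G_\eps$, the expected currents are then constant on $[0,t]$ up to $O(\ee^{-c/\eps})$. They vanish at time zero, since in the $S^z$ basis the state is real and the currents are imaginary. The currents in \eqref{formulas} vanish there too.

We may therefore assume that $f=\phi'$ with $\phi$ compactly supported. Then $f$ is the symmetric difference quotient of $\phi_\eps=\phi-\eps^2\phi''/24$ up to $O(\eps^4)$. Hence the time integral of $\cJ_\eps(f;s)$ equals $\cE_\eps(\phi_\eps;t)-\cE_\eps(\phi_\eps;0)$ up to $o(1)$ in norm. The claim follows since \eqref{formulas} satisfies the continuity equation. The proof for $j_\eps$ is the same.
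\end{proof}

\subsection{Conductances}

Let $\beta_{L},\mu_{L}$ and $\beta_R,\mu_R$ be the values at $-\infty$ and $+\infty$. Sending $t\to\infty$ after $\eps\to0$, the time-averaged currents of the chain become
\[
\cJ=\frac\pi{12}\bigl(\beta_L^{-2}-\beta_R^{-2}\bigr)+\frac K{4\pi}\bigl(\mu_L^2-\mu_R^2\bigr),\qquad j=\frac K{2\pi}(\mu_L-\mu_R)
\]
for every $v(x)$. For $\mu=0$, this is the formula of \cite{BeDo}. The dynamical derivation of the frequency-dependent conductivities in \cite{Moo} uses only \eqref{formulas}. Those conductivities, and their finite-frequency Wiedemann-Franz law, therefore hold for the chain if the scaling limit is taken first.

\section{Main tools}\label{Sec:Tools}

\subsection{The uniform chain}

On a ring, let $\sH_0=\frac L{2\pi}A_\eps(1,0)=\frac N{2\pi v_F}\sum_jh_j$.

\begin{proposition}\label{Prop:uniform}
(a) There is $C_0\ge1$ such that $\Lambda:=\sH_0+C_0\ge1$ for all even $N\ge4$.

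(b) Let $\Pi_R$ be the spectral projection onto $\Lambda\le R$, and fix a free ultrafilter. The space of classes $[\psi_N]$ with $\psi_N=\Pi_R\psi_N$ for some $R$ can be identified isometrically with $\cD$, in such a way that $[A_\eps(f,g)\psi_N]=A(f,g)[\psi_N]$ for all such sequences and all $f,g$.
\end{proposition}

Part (a) is proved in Appendix~\ref{App:A}, independently of the rest of the paper. Part (b) is proved in Appendix~\ref{App:B}, using Lemma~\ref{Lem:QEI} below, which needs only (a). By (b), the rank of $\Pi_R$ is bounded in $N$ for each $R$. Also, $\cH$ is a subspace of the ultraproduct that contains every sequence with bounded $\av{\psi_N,\Lambda\psi_N}$.

\subsection{Transfer operators in the spatial direction}\label{Sec:transfer}

Cut a ring at some of its bonds into blocks $I_1,\dots,I_m$. Consider an operator $\mathcal K$ that is a sum of terms inside the blocks, denoted $\mathcal K'$, and of a term $\sqrt{u_ju_{j+1}}(h_j+e)$ for each cut bond. With $(\Delta_x,\Delta_y,\Delta_z)=(1,1,\Delta)$, the latter equals
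\[
\frac12\sum_\alpha(B_j^\alpha)^2-\frac{2+\Delta}8(u_j+u_{j+1}),\qquad
B_j^\alpha=\sqrt{\Delta_\alpha}\bigl(\sqrt{u_j}S_j^\alpha+\sqrt{u_{j+1}}S^\alpha_{j+1}\bigr).
\]
We absorb the constants into $\mathcal K'$, each at its own site. Attach independent three-dimensional Brownian motions $\xi_j$ to the cut bonds, and solve the Stratonovich equation
\[
\dd U=\Bigl(-\mathcal K'\,\dd s+\ii\sum_{j,\alpha}B_j^\alpha\circ\dd\xi_j^\alpha\Bigr)U,\qquad U(0)=1 .
\]
It\^o's formula gives $\mathbb E\,U(1)=\ee^{-\mathcal K}$. The solution is a tensor product of factors $U_I$, each depending only on the motions $\xi,\xi'$ at the two ends of $I$. For an observable $O$ in $I$, the bounded kernel $X_I[O](\xi,\xi')=\Tr_I[O\,U_I(1)]$ defines a Hilbert-Schmidt operator on $L^2$ of Wiener space. For $O$ in $I_1$,
\begin{equation}\label{blocks}
\Tr[O\ee^{-\mathcal K}]=\Tr\bigl(X_{I_1}[O]\,X_{I_2}[1]\cdots X_{I_m}[1]\bigr).
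\end{equation}

Time reversal $\Theta$ is antiunitary and fixes $\ii S^\alpha$. The complex conjugate of a kernel is therefore the kernel of the time-reversed block, so that
\begin{equation}\label{double}
\|X_I[O]\|_2^2=\Tr\bigl[(O\otimes\Theta O\Theta^{-1})\,\ee^{-\mathcal K^{(2)}}\bigr].
\end{equation}
Here $\mathcal K^{(2)}$ belongs to the \emph{doubled ring}, formed by $I$ and its time-reversed mirror image.

\begin{lemma}[Energy inequality]\label{Lem:QEI}
For even $N\ge4$, all $u_j\ge0$, and all real $b_j$,
\begin{multline}\label{QEI}
\sum_j\sqrt{u_ju_{j+1}}\,h_j-\Delta\sum_j(b_{j-1}+b_j)\sqrt{u_j}\,S_j^z\\
\ge-\frac{|e|}2\sum_j\bigl(\sqrt{u_{j+1}}-\sqrt{u_j}\bigr)^2-\frac\Delta2\sum_jb_j^2-\frac C{N^2}\sum_ju_j .
\end{multline}
Consequently, on a ring of fixed length, for $f\in C^2$ and $g$ of bounded variation,
\begin{equation}\label{forms}
\pm A_\eps(f,g)\le C(\|f\|_{C^2}+\|g\|_{BV})\Lambda,\qquad A_\eps(f,g)\ge c\Lambda-C\quad\text{if }f>0 .
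\end{equation}
The constants do not depend on $\eps$. In the second bound, they depend on $f$ and $g$ only through these norms and $\min f$.
\end{lemma}

\begin{proof}
Cut every bond, and subtract $\sqrt\Delta\,b_j$ from $B_j^z$. This represents
\[
\mathcal K=\sum_j\Bigl[\sqrt{u_ju_{j+1}}(h_j+e)-\Delta(b_{j-1}+b_j)\sqrt{u_j}S^z_j+\frac\Delta2b_j^2\Bigr].
\]
The kernel $W_u$ of a site with $u_j=u$ is a positive constant times the trace of an $\mathrm{SU}(2)$ matrix that depends on $\xi+\xi'$. It is thus real and symmetric. The shift by $b_j$ inserts the unitary operator $V_j$ of multiplication by $\exp(-\ii\sqrt\Delta\,b_j\xi^z(1))$. Since $N$ is even, H\"older's inequality for Schatten norms gives
\[
\Tr\ee^{-\mathcal K}=\Tr\prod_jW_{u_j}V_j\le\prod_j\bigl(\Tr W_{u_j}^N\bigr)^{1/N}=\prod_j\Bigl(\Tr\ee^{-u_j\sum_i(h_i+e)}\Bigr)^{1/N}.
\]
Replace $(u,b)$ by $(\tau u,\sqrt\tau\,b)$ and let $\tau\to\infty$. By Proposition~\ref{Prop:uniform}(a), we get $\mathcal K\ge(e-CN^{-2})\sum_ju_j$. This implies \eqref{QEI}, because $\sum_j(u_j-\sqrt{u_ju_{j+1}})=\frac12\sum_j(\sqrt{u_{j+1}}-\sqrt{u_j})^2$.

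For $f>0$, take $u_j=f(x_j)/\eps v_F$ and $b_j=-g(x_j)/2\Delta\sqrt{u_j}$. The left side of \eqref{QEI} then differs from $A_\eps(f,g)$ by $O(1)$ in norm, and the right side is $O(1)$. Hence $A_\eps(f,g)\ge-C$. Applying this to $(f-\frac12\min f,g)$ gives the second bound in \eqref{forms}. Applying it to $(2\mp f,\mp g)$, for $f$ and $g$ of norm at most one, gives the first.
\end{proof}

The next proof splits the spectrum into a low and a high part, as is done for modular invariant partition functions in \cite{HKS}.

\begin{lemma}\label{Lem:trace}
For every $\tau>0$, the traces $Z_N(\tau)=\Tr\ee^{-\tau\sH_0}$ are bounded in $N$.
\end{lemma}

\begin{proof}
The Schatten norms $\|W_u\|_N$ decrease with $N$. For even $N'\le N$ and $r=N/N'$, this says that
\begin{equation}\label{sub}
Z_N(\tau/r)\le Z_{N'}(\tau)^r .
\end{equation}
Let $n$ bound the number of eigenvalues of $\sH_0$ below $6C_0$ for all $N$. Since $\sH_0\ge1-C_0$, we can choose $\tau$ so large that $n\ee^{\tau(C_0-1)}+1\le\ee^{\tau C_0}$ and that $Z_N(\tau)\le\ee^{\tau C_0}$ for $4\le N\le12$. For larger $N$, choose $N'$ with $2\le r\le3$. By induction,
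\[
Z_N(\tau)\le n\ee^{\tau(C_0-1)}+\ee^{-3\tau C_0}Z_N(\tau/r)\le n\ee^{\tau(C_0-1)}+1\le\ee^{\tau C_0}.
\]
All other values of $\tau$ follow from \eqref{sub} and the lower bound on $\sH_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:ring}}

Fix a free ultrafilter. By Proposition~\ref{Prop:uniform}(b), \eqref{funcalc} holds for every $A_\eps(f,g)$.

Let $f>0$, and let $a_{i,N}$ and $\psi_{i,N}$ be the ordered eigenvalues and orthonormal eigenvectors of $A_\eps(f,g)$. By \eqref{forms} and the min-max principle, $c\lambda_{i,N}-C\le a_{i,N}\le C\lambda_{i,N}$, where $\lambda_{i,N}$ are the eigenvalues of $\Lambda$. Thus $a_i=\lim a_{i,N}$ is finite and tends to infinity with $i$. By \eqref{forms} again, $\av{\psi_{i,N},\Lambda\psi_{i,N}}$ is bounded in $N$. So the classes $\psi_i=[\psi_{i,N}]$ lie in $\cH$, and by \eqref{funcalc} they are orthonormal eigenvectors of $A(f,g)$ with eigenvalues $a_i$.

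They also span $\cH$. Indeed, a vector in $\cD$ has a representative with bounded expectation of $A_\eps(f,g)$, so for large $i$ its component orthogonal to $\psi_1,\dots,\psi_i$ has squared norm at most $C/a_i$. This proves the convergence of eigenvalues. By Lemma~\ref{Lem:trace}, the tails of $\sum_i(1+|a_{i,N}|)\ee^{-a_{i,N}}$ are small uniformly in $N$. For $G_\eps$, this completes (a). Expanding the trace in the $\psi_{i,N}$ and applying \eqref{funcalc} repeatedly gives \eqref{multi}.

For \eqref{one}, call a sequence of unit vectors \emph{regular} if $\av{\psi_N,A_\eps(f,g)\psi_N}$ has a finite limit, equal to the quadratic form of $A(f,g)$ at $[\psi_N]$, for one pair with $f>0$. For any pair with $f>0$, the limit is at least this form, by \eqref{funcalc}. Applying that inequality to $(f\pm\delta\tilde f,g\pm\delta\tilde g)$ with $\delta$ small shows that a regular sequence gives the correct limit for every pair $(\tilde f,\tilde g)$. The eigenvectors $\psi_{i,N}$ of $G_\eps$ are regular. So are $\ee^{-\ii H_\eps t}\psi_{i,N}$, since the expectation of $H_\eps$ is conserved. Finally, \eqref{forms} implies
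\begin{equation}\label{evolved}
\pm A_\eps(f,g;t)\le C(H_\eps+C)\le C'(G_\eps+C'),
\end{equation}
which controls the tail of the sum over $i$. This proves \eqref{one}. The ground state of $A(f_0,0)$ is unique by \eqref{flat}, and the same argument applies to it. \qed

\subsection{Proof of Theorem~\ref{Thm:line}}

Choose $\ell$ so large that $[1-\ell,\ell-1]$ contains the Lieb-Robinson cones of all observables in question. Up to $O(\ee^{-c/\eps})$ in norm, we may then evolve them with the part of $H_\eps$ inside $I=(-\ell,\ell]$. This holds on the line and on any ring that contains $I$.

Cut the $k$th ring into $I$, the return interval $I'$, and $k$ unit blocks on either side. Apply Sect.~\ref{Sec:transfer} to $G_\eps$, with $u_j=u_{j+1}$ at each cut bond and the constant in $h_j$ shared equally between its ends. If $W_\pm$ are the operators of the unit blocks, the expectation of an observable $O$ in $I$ is
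\begin{equation}\label{ratio}
\av O_{\eps,k}=\frac{\Tr\bigl(X_I[O]\,W_+^k\,X_{I'}[1]\,W_-^k\bigr)}{\Tr\bigl(X_I[1]\,W_+^k\,X_{I'}[1]\,W_-^k\bigr)} .
\end{equation}
On each doubled ring, $\beta v$ is smooth and $\beta\mu$ has at most two jumps. So \eqref{double}, \eqref{forms}, and Lemma~\ref{Lem:trace} give, uniformly in $\eps$,
\[
\|X_I[O]\|_2\le C\|O\|,\qquad \|X_{I'}[1]\|_2\le C,\qquad\|W_\pm\|_2\le C .
\]

We next show that $W=W_\pm$ has a spectral gap uniformly in $\eps$. (It is not self-adjoint if $\mu\ne0$.) For $k\ge2$, $\Tr W^k$ is the partition function of a uniform ring of length $k$. By Theorem~\ref{Thm:ring} and \eqref{logZ}, after dividing $W$ by a positive constant, it converges as $\eps\to0$ to $1+O(\ee^{-ck})$. The entire functions $\det_2(1-\zeta W)$ are locally bounded uniformly in $\eps$ and equal $\exp(-\sum_{k\ge2}\zeta^k\Tr W^k/k)$ near zero. They therefore converge locally uniformly, to a function whose only zero in $|\zeta|<\ee^c$ is a simple one at $\zeta=1$. So $W$ has an algebraically simple eigenvalue $w_\eps\to1$. Carleman's inequality \cite[Sect.~XI.6]{DuSc},
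\[
\|{\det}_2(1-\zeta W)\,(1-\zeta W)^{-1}\|\le\exp\tfrac12\bigl(1+|\zeta|^2\|W\|_2^2\bigr),
\]
bounds the resolvent uniformly on $|\zeta|=\ee^{c/2}$ and on a small circle around $1$. Hence $w_\eps^{-k}W^k=P+O(\ee^{-ck/3})$ in norm, with $\|P\|\le C$, uniformly for small $\eps$.

Normalize $W_\pm$ in \eqref{ratio} in this way. For fixed $k$, the denominator converges as $\eps\to0$, and by \eqref{logZ} its limit is bounded away from zero for large $k$. It follows that
\begin{equation}\label{uniformk}
|\av O_{\eps,k}-\av O_\eps^\infty|\le C\ee^{-ck}\|O\|
\end{equation}
for all large $k$ and small $\eps$. Together with Theorem~\ref{Thm:ring}, this proves \eqref{multi}, including the existence of its right side.

For \eqref{one}, let $B$ be the localized version of $A_\eps(f,g;t)$, whose norm diverges with $1/\eps$. Let $X(s)$ be the operator $X_I[1]$ with $sB$ added to $G_\eps$, for complex $s$. The bound \eqref{evolved} holds on the doubled ring for $B$ and for its mirror image. Since $|\Tr\ee^{Y+\ii Y'}|\le\Tr\ee^Y$ for Hermitian $Y,Y'$, \eqref{double} gives $\|X(s)\|_2\le C$ for $|s|\le c$. By Cauchy's estimate, $\|X'(0)\|_2\le C$. Now $\av B_{\eps,k}$ is given by \eqref{ratio} with $-X'(0)$ in place of $X_I[O]$. So \eqref{uniformk} holds for $B$ without the factor $\|B\|$, and Theorem~\ref{Thm:ring} applies again. \qed

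\section{Concluding remarks}\label{Sec:Conc}

We derived inhomogeneous CFT, with its spectrum, non-equilibrium states, and real-time dynamics, from the modulated $XXZ$ chain. The heuristic argument in \cite{Moo} avoids half filling because of the umklapp interaction. Our results are at half filling, up to fields of order $\eps$, and show that this interaction does not affect the limit, even at $\Delta=1$ where it is marginal.

Several cases are not covered. Reflection positivity, in the form used here, fails for $\Delta<0$ and in magnetic fields of order one. We assumed $v>0$, which excludes the exact sine-square deformation. We did not treat vertex operators, and we obtained no rate of convergence. It would be especially interesting to let $\Delta$ vary in space, since the expected limit then has a position-dependent $K$ and is no longer conformal.

\appendix

\section{Transfer-matrix estimates}\label{App:A}

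In both appendices, $L=1$ and $N$ is even and large. We need the uniform chain with a twist $\varphi\in\mathbb R$, so from now on $h_j$ stands for $\ee^{-2\pi\ii\varphi S^z_{j+1}/N}h_j\ee^{2\pi\ii\varphi S^z_{j+1}/N}$. Put
\[
\sH(f)=\frac N{2\pi v_F}\sum_jf\bigl(\tfrac{j+1/2}N\bigr)h_j,\quad
\rho(f)=\sum_jf\bigl(\tfrac jN\bigr)S_j^z,\quad
\sj(f)=\frac1{v_F}\sum_jf\bigl(\tfrac{j+1/2}N\bigr)\ii[h_j,S^z_{j+1}],
\]
and write $\sH_n$, $\rho_n$, $\sj_n$ for $f=\ee^{-2\pi\ii nx}$, and $Q=\rho_0$. Then
\begin{equation}\label{latcomm}
[\sH_n,\rho_m]=-\frac N\pi\sin\frac{\pi m}N\,\sj_{n+m},\qquad\partial_\varphi\sH_0=\sj_0 .
\end{equation}
In this appendix, constants are independent of $N$, $\nu$, and $\varphi$.

\subsection{Algebraic facts}

With $[\theta]=\sinh(\nu\theta)/\nu$, define on $\mathbb C^2\otimes\mathbb C^2$
\[
\cR_0(\theta)=1\oplus\frac1{[\theta-\ii\pi]}\begin{pmatrix}[\theta]&-[\ii\pi]\\-[\ii\pi]&[\theta]\end{pmatrix}\oplus1,\qquad
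\cR(\theta)=\cR_0(\theta)\exp\Bigl(\ii\int_0^\infty\frac{\dd k}k\,\kappa(k)\sin k\theta\Bigr).
\]
The following properties are standard \cite{Bax,ZaZa}. The matrix $\cR$ is holomorphic for $-\pi<\Im\theta<2\pi$ and bounded on closed substrips. It is unitary for real $\theta$, equals the flip at $\theta=0$, and satisfies the Yang-Baxter equation. Moreover,
\begin{equation}\label{crossing}
\cR(\theta)\cR(-\theta)=1,\qquad\cR_{aj}(\ii\pi-\theta)=-\sigma^y_a\cR_{aj}(\theta)^{t_a}\sigma_a^y ,
\end{equation}
where $t_a$ is transposition in the first factor. With an auxiliary space $a$, set
\[
\cL_{aj}=\ee^{\ii\pi\varphi\sigma^z_a/N}\cR_{aj}(\theta),\qquad M_a=\cL_{a1}\cdots\cL_{aN},\qquad\st=\tr_aM_a,\qquad\sS=\tr_a\sigma_a^zM_a .
\]
We usually regard these as functions of $z=\ee^\theta$, so that $0\le\Im\theta\le\pi$ is the upper half-plane. We have
\begin{equation}\label{RMM}
\cR_{ab}(\theta_1-\theta_2)M_a(z_1)M_b(z_2)=M_b(z_2)M_a(z_1)\cR_{ab}(\theta_1-\theta_2).
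\end{equation}
The $\st(z)$ commute with each other and with $Q$, and $\st(z)^*=\st(-\bar z)$ by \eqref{crossing}. Let $\mathcal T$ be the translation with $\mathcal TS_j\mathcal T^{-1}=S_{j-1}$. At $\theta=0$,
\begin{equation}\label{charges}
\st(1)=\mathcal T\ee^{2\pi\ii\varphi Q/N},\qquad\partial_\theta\log\st=\frac{2\pi\ii}N\sH_0,\qquad\partial_\theta^2\log\st=-\frac1{v_F^2}\sum_j[h_{j-1},h_j].
\end{equation}
Also, $\partial_\varphi\st=\ii\pi\bar\sS$, where $\bar\sS$ is the average of the translates of $\sS$.

For real $\theta$, $M_a$ is unitary. For $\Im\theta=\pi$, its transpose in the chain is unitary. By the three-lines theorem, \emph{the four entries of $M_a(z)$ have norm at most one in the upper half-plane}.

By \eqref{crossing}, $\cR_{aj}(\theta)\cR_{a'j}(\theta+\ii\pi)$ acts as $-1$ on the singlet of $a$ and $a'$. This is the fusion of \cite{KRS}. Thus the product of $M_a$ at $\theta$ and $M_{a'}$ at $\theta+\ii\pi$ is block triangular, with singlet block $1$. If $M^{(3)}(z)$ denotes its triplet block, then
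\begin{equation}\label{inversion}
\st(z)\,\st(\ee^{\ii\pi}z)=1+\tr M^{(3)}(z).
\end{equation}
Relations of this kind are the basis of finite-size calculations such as \cite{KlPe}. The next lemma controls the right side on all states. Put
\[
\omega(z)=\Bigl|\frac{z-1}{z+1}\Bigr|^N,\qquad\av z=\max(|z|,1/|z|),\qquad\mathbb A_r=\{z:\av z\le r,\ \Im z\ge0\}.
\]

\begin{lemma}\label{Lem:fusion}
For $\Re z\ge0$, the diagonal entries of $M^{(3)}(z)$ have norm at most $\omega(z)$, and the other entries have norm at most $\Delta^{-1/2}\omega(z)$.
\end{lemma}

\begin{proof}
The twist contributes diagonal unitaries, which we may ignore. Conjugate the triplet by $\mathrm{diag}(1,\Delta^{-1/2},1)$. Multiplying out, the triplet block for one site is $[\theta]/([\ii\pi-\theta][\ii\pi+\theta])$ times the operator equal to $[\theta-\ii\pi]$ on $|{\pm1},\pm\frac12\rangle$ and to
\[
\begin{pmatrix}[\theta+\ii\pi]&-\sqrt{2\Delta}\,[\ii\pi]\\-\sqrt{2\Delta}\,[\ii\pi]&[\theta]\end{pmatrix}
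\]
on the span of $|{\pm1},\mp\frac12\rangle$ and $|0,\pm\frac12\rangle$. Since $\sin^2\frac{3\pi\nu}2=\sin^2\frac{\pi\nu}2+2\Delta\sin^2\pi\nu$, this block is unitary for $\Im\theta=-\pi/2$, and its transpose in the site is unitary for $\Im\theta=\pi/2$. So the entries of the product have norm at most one on both lines. They are bounded and holomorphic in between, and vanish to order $N$ at $\theta=0$. The Schwarz lemma bounds them by $|\tanh(\theta/2)|^N=\omega(z)$.
\end{proof}

\subsection{Eigenvalues}

\begin{lemma}\label{Lem:odd}
Let $4\le r\le N$, and let $\Psi$ be holomorphic near $\mathbb A_r$ with values in a Banach space. Suppose that $\|\Psi\|\le B$ on $\mathbb A_r$ and $\|\Psi(x)+\Psi(-x)\|\le B\omega(x)$ for $1/r\le x\le r$. Then $\alpha_\pm=\frac12[\Psi(1)\pm\Psi'(1)]$ are $O(B/r)$, and
\[
\Psi(z)=\alpha_+z+\alpha_-/z+O\bigl(B\av z^3/r^3\bigr)
\]
for $z\in\mathbb A_{r/2}$ on the imaginary axis or the unit circle. At $z=1$, the expansion may be differentiated twice.
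\end{lemma}

\begin{proof}
By Cauchy's formula, $\Psi(z)$ is the integral of $(2\pi\ii)^{-1}\Psi(\zeta)\,2z/(\zeta^2-z^2)$ over $\partial\mathbb A_r$. The two real segments combine into one integral of $\Psi(x)+\Psi(-x)$. Write the kernel as
\[
\frac{2z}{\zeta^2}+\frac{2z^3}{\zeta^2(\zeta^2-z^2)}\quad(|\zeta|\ge1),\qquad-\frac2z+\frac{2\zeta^2}{z(\zeta^2-z^2)}\quad(|\zeta|<1).
\]
Since $\omega(x)\le\ee^{-2N/\av x}$, the first terms give multiples of $z$ and $1/z$ with coefficients $O(B/r)$. The second terms give $O(B\av z^3/r^3)$. Here we use $|x^2-z^2|=x^2+|z|^2$ on the imaginary axis, and $|x^2-z^2|\ge|x^2-1|$ on the unit circle together with the zero of $\omega$ at $1$. That zero also allows two derivatives at $z=1$. Evaluating there identifies the coefficients with $\alpha_\pm$ up to $O(B/r^3)$.
\end{proof}

\begin{lemma}\label{Lem:eig}
There is $C_0\ge1$ with $\Lambda=\sH_0+C_0\ge1$. Consider a joint eigenvector of the $\st(z)$, with eigenvalues $t(z)$, $E$, and $\lambda$ for $\st(z)$, $\sH_0$, and $\Lambda$.
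\begin{enumerate}
\item[(a)] $|t(\ii)|\le\ee^{(C-c\lambda)/N}$.
\item[(b)] If $\lambda\le R\le cN$, then $|t|\ge c$ on $\mathbb A_{cN/R}$.
\item[(c)] In that case, $t(1)=\varsigma\ee^{2\pi\ii p/N}$ with $\varsigma=\pm1$ and $|p|\le CR$. With $E^\pm=(E\pm p)/2$,
\begin{equation}\label{expansion}
\varsigma\,t(\ii y)=1-\frac{2\pi}N\bigl(E^+y+E^-/y\bigr)+O\bigl((R\av y/N)^2\bigr)\qquad\text{for }\av y\le cN/R .
\end{equation}
Moreover, $\partial_\theta^2\log t=2\pi\ii p/N+O((R/N)^3)$ at $\theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{inversion} and Lemma~\ref{Lem:fusion}, $\bigl||t(\pm x)|^2-1\bigr|\le3\omega(x)$ for $x>0$. A zero $\zeta$ of $t$ in the first quadrant must satisfy $3\omega(\zeta)\ge1$. By the symmetry $z\mapsto-\bar z$, every zero in the upper half-plane with $\av\zeta\le cN$ therefore has $\Im\zeta\ge|\zeta|/2$.

Let $U$ be the Poisson integral of $\frac32\omega(|x|)$. The canonical factorization of the bounded function $t$ gives
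\begin{equation}\label{Riesz}
U(z)-\log|t(z)|=\sum_\zeta\log\Bigl|\frac{z-\bar\zeta}{z-\zeta}\Bigr|+\int_{\mathbb R}\frac{\Im z}{|z-x|^2}\,\dd m(x)+m_\infty\Im z ,
\end{equation}
with $m\ge0$ and $m_\infty\ge0$. For $\av x\le cN$, the measure $m$ has density at most $C\omega(|x|)$. Both $U(\ii)$ and the normal derivative of $U$ at $1$ are $O(1/N)$. By \eqref{charges}, the normal derivative of \eqref{Riesz} at $1$ thus reads
\begin{equation}\label{energy}
\frac{2\pi E}N+O\Bigl(\frac1N\Bigr)=\sum_\zeta\frac{2\Im\zeta}{|1-\zeta|^2}+\int\frac{\dd m(x)}{(1-x)^2}+m_\infty=:\eta .
\end{equation}
This shows that $E\ge-C$ and $\eta\le C\lambda/N$. The zeros stay away from $1$, and the interval $|x-1|\le\frac12$ contributes $O(1/N)$ to $\eta$. Comparing term by term, \eqref{Riesz} at $z=\ii$ is at least $c\eta-C/N$. This proves (a).

A zero with $\av\zeta\le cN$ contributes at least $1/(4\av\zeta)$ to $\eta$. So there is none in $\mathbb A_{2r}$ if $r=cN/R$ with $c$ small. For $z\in\mathbb A_r$, each contribution to \eqref{Riesz} from outside $\mathbb A_{2r}$ is at most $C\av z$ times the corresponding contribution to $\eta$. The remaining part of $m$ has bounded density. Hence $-\log|t(z)|\le Cr\eta+C\le C$, which is (b).

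Lemma~\ref{Lem:odd} now applies to $\Psi=t-1/t$, since $\Psi(x)+\Psi(-x)=2\Re t(x)\,(1-|t(x)|^{-2})$. After decreasing $c$, $\Psi$ is small on the connected set formed by the unit semicircle and the segment in \eqref{expansion}. There $t=\varsigma+\Psi/2+O(\Psi^2)$ with a fixed sign. By \eqref{charges}, $\alpha_\pm=2\pi\ii\varsigma(p\pm E)/N+O((R/N)^3)$, and \eqref{expansion} follows. The last claim follows from $\partial_\theta^2\Psi=\Psi+O((R/N)^3)$ at $\theta=0$.
\end{proof}

In particular, Proposition~\ref{Prop:uniform}(a) holds, after enlarging $C_0$ to cover small $N$.

\subsection{Decoupling of right and left movers}

\begin{lemma}\label{Lem:chiral}
Let $z_1,z_2$ lie on the positive imaginary axis, with $d=|\theta_1-\theta_2|\ge1$. Then
\[
\|[\sS(z_1),\st(z_2)]\|\le\frac C{[d]},\qquad\|[[X_n,\st(z_1)],\st(z_2)]\|\le\frac{Cn^2}d\quad\text{for }X_n=\rho_n,\ \sH_n .
\]
\end{lemma}

\begin{proof}
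Write $\cR_0=\cR_0(\theta_1-\theta_2)$, which is unitary. By \eqref{RMM}, the first commutator equals $\tr_{ab}[(\sigma^z_a-\cR_0^{-1}\sigma_a^z\cR_0)M_aM_b]$. The off-diagonal entries of $\cR_0$ are $O(1/[d])$, which gives the first bound. By spin conservation at each vertex, $[\sum_jg_jS^z_j,\st]$ is a sum of translates of $\sS$ with coefficients $(g_{j-1}-g_j)/2$. This settles $\rho_n$.

Differentiating the Yang-Baxter equation shows that $[h_j,\cL_j\cL_{j+1}]$ equals $\cL_j'\cL_{j+1}-\cL_j\cL'_{j+1}$ times a constant of modulus $v_F$. So $[\sH_n,\st(z_1)]$ is the derivative at $s=0$ of $\st_s=\tr_a\prod_j\cL_{aj}(\theta_1+s\xi_j)$, for numbers $\xi_j$ with $\sum_j|\xi_j-\xi_{j-1}|\le Cn^2$. With $\cR_j=\cR_0(\theta_1+s\xi_j-\theta_2)$, the Yang-Baxter equation at each site gives
\[
\st(z_2)\st_s=\tr_{ab}\prod_j\bigl(\cR_{j-1}^{-1}\cR_j\,\cL_{aj}\cL_{bj}\bigr),\qquad\st_s\st(z_2)=\tr_{ab}\prod_j\cL_{aj}\cL_{bj}.
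\]
Subtract and differentiate at $s=0$. The derivatives of the $\cL_{aj}$ cancel. What is left is a sum of translates of $\tr_{ab}[\cR_0^{-1}\cR_0'M_aM_b]$ with coefficients $\xi_j-\xi_{j-1}$, and $\|\cR_0'\|\le C/d^2$.
\end{proof}

\section{Proof of Proposition~\ref{Prop:uniform}(b)}\label{App:B}

We first construct the currents in the limit, then determine the spectrum by varying $\nu$ up to the free-fermion point $\nu=\frac12$, and finally identify the energy density. Unless stated otherwise, constants are uniform for $(\nu,\varphi)$ in compact subsets of $[0,\frac12)\times\mathbb R$.

Add a twist angle $2\pi sf/N$ on each bond, with $f$ evaluated at the bond. The result is unitarily equivalent to a uniformly twisted chain. Lemma~\ref{Lem:eig} and Taylor's formula thus give, uniformly in $\nu$,
\begin{equation}\label{dia}
\Lambda+s\,\sj(f)+Cs^2\|f\|_\infty^2\ge0\quad(s\in\mathbb R),\qquad\text{so that}\qquad\|\Pi_R\,\sj_0\Pi_R\|^2\le CR .
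\end{equation}
Changing the twist by $\chi$ changes $\sH(f)$ by $\chi\sj(f)+O(\chi^2\|f\|_\infty)$. Hence the operators $\Lambda$ for different twists are comparable, and by \eqref{forms},
\begin{equation}\label{formstw}
\pm\sH(f),\ \pm\rho(f),\ \pm\sj(f)\ \le\ C\|f\|_{C^2}\Lambda .
\end{equation}

\subsection{High-energy tails}

\begin{lemma}\label{Lem:tight}
There is $C_1$ such that, for $X_n=\rho_n,\sH_n$, fixed $R_0\ge1$, $|n|\le\sqrt N$, and $R_1=C_1(R_0+|n|)$,
\[
\|(1-\Pi_{R_1})X_n\Pi_{R_0}\|\le C(R_0)\,n^2(\log N)^{-1/2}.
\]
\end{lemma}

\begin{proof}
We use that $\|Y\|\le\|B_1Y-YB_2\|/\delta$ if $B_1$ and $B_2$ are self-adjoint with spectra on opposite sides of a gap of length $\delta$.

Consider a shell $R<\Lambda\le2R$ with $R_1\le R\le N^{0.9}$, and fix the sign $\varsigma$. The operator $X_n$ multiplies the eigenvalue of $\st(1)$ by $\ee^{-2\pi\ii n/N}$. It therefore preserves $\varsigma$ and lowers $p$ by $n$. If $C_1$ is large, it maps the range of $\Pi_{R_0}$ only to states of the shell with $E^\pm\ge R/4$. Take $y=\delta N/R$ with a small fixed $\delta$. By \eqref{expansion}, both $\varsigma\st(\ii y)$ and $\varsigma\st(\ii/y)$ are at most $1-\delta$ on these states and at least $1-\delta/2$ on the range of $\Pi_{R_0}$. By Lemma~\ref{Lem:chiral}, this block of $X_n$ has norm at most $Cn^2/\log N$. Summing the squares over the $O(\log N)$ shells gives the stated bound.

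It remains to treat $\Lambda>R=N^{0.9}$. Let $Y$ be a sum over the sites of uniformly bounded terms of bounded range. For a unit vector in the range of $\Pi_{R_0}$,
\[
\av{Y^*\Lambda Y}\le\av{[Y^*,[\Lambda,Y]]}+2R_0\|Y\|^2\le CR_0N^2 ,
\]
so $\|(1-\Pi_R)Y\Pi_{R_0}\|\le CN^{0.55}$. Now $[\sH_0,\rho_n]=nY$ for such a $Y$. The total energy current is conserved by \eqref{charges}, so the second time derivative of $h_j$ is a second difference of local terms. Hence $[\sH_0,[\sH_0,\sH_n]]=n^2NY$ for another such $Y$. The two tails are therefore $O(|n|N^{-0.35})$ and $O(n^2N^{-0.25})$.
\end{proof}

Together with \eqref{formstw} and the trivial bound $\|X_n\|\le CN^2$, this gives $\|X_n\Pi_{R_0}\|\le C(R_0)(1+n^4)$ for all $n$. Fourier series of smooth test functions may therefore be summed uniformly in $N$.

\subsection{Current algebra and change of twist}

Fix a free ultrafilter. We allow $\nu$ to be a sequence $\nu_N$ with limit in $[0,\frac12)$. Until the end of the proof, $\cD$ denotes the space of classes $[\psi_N]$ with $\psi_N=\Pi_R\psi_N$ for some $R$, and $\cH$ its closure. The space $\cH$ does not depend on $\varphi$.

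By Lemma~\ref{Lem:tight}, $[\psi_N]\mapsto[X_n\psi_N]$ defines operators $\sH_n$ and $\rho_n$ from $\cD$ to $\cD$. The eigenvalues $p$ define an operator $\sP$. Matrix elements of a product of two $X_n$ converge to those of the product of the limits, since one factor can act on each side. By \eqref{latcomm}, the matrix elements of $\sj_n$ thus define operators on $\cD$, and
\begin{equation}\label{limcomm}
[\rho_n,\rho_m]=0,\qquad[\sH_n,\rho_m]=-m\,\sj_{n+m},\qquad[\sP,X_n]=-nX_n,\qquad[\sH_n,\sH_{-n}]=2n\sP .
\end{equation}
For the last identity, the lattice commutator is $2\ii(N/2\pi v_F)^2\sin(2\pi n/N)\sum_j[h_{j-1},h_j]$, and we use \eqref{charges} and Lemma~\ref{Lem:eig}(c).

Take $z_1=\ii\delta N$ and $z_2=\ii/\delta N$ in Lemma~\ref{Lem:chiral}, insert \eqref{expansion}, and let $N\to\infty$ and then $\delta\to0$. This gives $[[X_n,\sH_0+\sP],\sH_0-\sP]=0$, that is, the wave equation
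\begin{equation}\label{wave}
[\sH_0,[\sH_0,X_n]]=n^2X_n .
\end{equation}

\begin{lemma}\label{Lem:currents}
Put $J_n^+=(\rho_n+\sj_n)/2$ and $J^-_{-n}=(\rho_n-\sj_n)/2$. There is a symmetric operator $k$ on $\cD$, commuting with $\sH_0$ and all $J_n^\pm$, such that
\[
[\sH_0,J_n^\pm]=-nJ_n^\pm,\qquad[J_n^\pm,J_m^\pm]=nk\,\delta_{n+m,0},\qquad[J_n^+,J_m^-]=0 .
\]
If the twist is increased by $\chi$, then $\cD$ and $\rho_n$ are unchanged, and $\sH_n$ becomes
\begin{equation}\label{flow}
\sH_n+\chi\,\sj_n+\chi^2k\,\delta_{n,0}.
\end{equation}
\end{lemma}

\begin{proof}
Say that $Y$ has degree $d$ if $[\sH_0,Y]=dY$. Operators of different degrees are linearly independent. By \eqref{wave} and \eqref{limcomm}, for $n\ne0$ each of $\sH_n,\rho_n,\sj_n$ is a sum of parts of degrees $\pm n$, and $J_n^\pm$ has degree $-n$. The operator $\sj_0=[\sH_n,\rho_{-n}]/n$ has degrees in $\{0,\pm2n\}$ for every $n\neq0$, and hence has degree zero.

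If $n$, $m$, and $n+m$ are non-zero, the parts of degrees $\pm(n+m)$ of $[\rho_n,\rho_m]=0$ give $[J_n^\pm,J_m^\pm]=0$. The Jacobi identity for $\sH_l,\rho_n,\rho_m$ shows that $k_b=-[\sj_{b-m},\rho_m]/2m$ does not depend on $m\ne0$. For $b\ne0$ and $m\ne b$, it has only the degrees $\pm(b-2m)$, so it vanishes. Similarly, $k=k_0$ has degree zero. Commuting $[\sj_n,\rho_m]=-2mk\delta_{n+m,0}$ with $\sH_0$ gives $[\sj_n,\sj_m]=0$. This proves the commutation relations. Since $k=[J_n^+,J^+_{-n}]/n$ for every $n\neq0$, it is symmetric and commutes with all $J_m^\pm$.

Averaging over the group $\ee^{\ii s\sH_0}$ shows that the parts of definite degree obey the form bounds implied by \eqref{formstw}. Hence each of $Y=\sH(f),\rho(f),\sj(f)$, and also $[\Lambda,Y]$, is bounded from the domain of $\Lambda^{l+1}$ to that of $\Lambda^l$ for all $l\ge0$. By Nelson's commutator theorem, $Y$ is then essentially self-adjoint on $\cD$, and $\ee^{\ii Y}$ preserves $C^\infty(\Lambda)$; see \cite[Sect.~2]{ToLa}. Integrating the commutation relations on $C^\infty(\Lambda)$ yields
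\[
\ee^{-\ii\rho(g)}\sH(f)\ee^{\ii\rho(g)}=\sH(f)+\frac1{2\pi}\sj(fg')+\frac k{4\pi^2}\int fg'^2 .
\]

Let $f$ be supported in a proper arc, and let $g'=2\pi\chi$ near that arc. On the lattice, the left side is then exactly $\tilde\sH(f)$, where a tilde indicates the increased twist. By \eqref{funcalc}, this identity between self-adjoint operators holds in the limit. For $\psi\in\cD$ and $\tilde\psi\in\tilde\cD$, we obtain
\[
\av{\tilde\sH(f)\tilde\psi,\psi}=\bigl\langle\tilde\psi,\bigl(\sH(f)+\chi\sj(f)+\chi^2k\textstyle\int f\bigr)\psi\bigr\rangle ,
\]
and by linearity this holds for all $f$. For $f=1$, the operator on the right is essentially self-adjoint on $\cD$, since $\sj_0$ and $k$ have degree zero. It thus equals $\tilde\sH_0$. So $\Lambda$ and $\tilde\Lambda$ commute, and as they are comparable, $\tilde\cD=\cD$. Now \eqref{flow} follows. The limit of $\rho(f)$ is independent of the twist by \eqref{funcalc}.
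\end{proof}

\subsection{Change of anisotropy}

In the continuum, changing $K$ is a perturbation by $J_+J_-$ \cite{KaBr}. The next lemma is the lattice version of this. Its proof uses a functional equation of the type found in \cite{AuKl}, for a trace over two auxiliary spaces similar to that in \cite{Poz}.

For $0<\nu<\frac12$, the commuting Hermitian matrices $\st(\ii y)$ and $Q$ are analytic in $\nu$. By Rellich's theorem, they have an orthonormal joint eigenbasis that is analytic in $\nu$.

\begin{lemma}\label{Lem:nu}
Fix $\varphi$, $q$, and $R$. Let $\psi(\nu)$ be such an eigenvector with $Q=q$ and with $\lambda(\nu)\le R$ on $[\nu_1,\nu_2]$. The following hold as $N\to\infty$, uniformly in $\psi$, $\nu_1$, and $\nu_2$.
\begin{enumerate}
\item[(a)] For all small $\delta$, and with $C$ independent of $\nu$,
\[
|E(\nu_2)-E(\nu_1)|\le C\delta+\frac C\delta\int_{\nu_1}^{\nu_2}\frac{\dd\nu}{\sqrt{\cos\pi\nu}}+o(1).
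\]
\item[(b)] If $[\nu_1,\nu_2]$ lies in a fixed compact subset of $(0,\frac12)$, then
\[
E(\nu_2)-E(\nu_1)=\frac12\int_{\nu_1}^{\nu_2}\dd\nu\,\bigl(\|\Pi_{2R}\,\sj_0\psi\|^2-q^2\bigr)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a functional equation.} Let $\cX=\cR^{-1}\partial_\nu\cR$. The non-trivial entries of $\cR_0$ are $\cos\pi\nu+\ii\sin\pi\nu\coth\nu(\theta-\ii\pi)$ and $-\ii\sin\pi\nu/\sinh\nu(\theta-\ii\pi)$. The $\nu$-derivative of the integral in $\cR$ is
\[
-\int_0^\infty\frac{\dd k}k\,\frac{\tanh(\pi\nu k/2)}\nu\,\frac{\pi k/2}{\sinh^2(\pi k/2)}\,\sin k\nu\theta .
\]
These formulas show that $\cR^{\pm1}$ and $\cX$ are bounded on $|\Im\theta|\le\pi/2$, uniformly in $\nu$. They also give $\cX(0)=0$, and $\cX(\theta)\to-\frac{\ii\pi}2\sigma^z\otimes\sigma^z$ as $\nu\theta\to+\infty$. Define
\[
\sD(z_1,z_2)=\tr_{ab}\bigl[\cX_{ab}(\theta_1-\theta_2)M_a(z_1)M_b(z_2)\bigr].
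\]
By \eqref{RMM} and \eqref{crossing}, $\sD(z_1,z_2)=-\sD(z_2,z_1)$. Since $M_b(1)$ is the flip of $b$ and the site $N$ times $\st(1)$, the operator $\sD(z_1,1)\st(1)^{-1}$ is the term of $\partial_\nu\st(z_1)$ in which the last factor is differentiated.

Let $z_1=\ii\delta N$, let $x=\ee^\theta>0$, and put $\mathcal S=\cR_{ab}(\theta-\theta_1)\cR_{a'b}(\theta+\ii\pi-\theta_1)$. The product rule and \eqref{RMM} give
\[
\sD(x,z_1)\st(-x)+\st(x)\sD(-x,z_1)=\tr_{aa'b}\bigl[\mathcal S^{-1}(\partial_\nu\mathcal S)M_a(x)M_{a'}(-x)M_b(z_1)\bigr].
\]
On the singlet of $a$ and $a'$, we have $\mathcal S=-1$ for every $\nu$. So only the triplet block contributes to the trace, which is $O(\Delta^{-1/2}\omega(x))$ by Lemma~\ref{Lem:fusion}. In view of Lemma~\ref{Lem:eig}(b), we can apply Lemma~\ref{Lem:odd}, with $r=cN/R$ and $B=C\Delta^{-1/2}$, to
\[
\Psi(z)=\frac{\av{\psi,\sD(z_1,z)\psi}}{t(z_1)t(z)} .
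\]
The Hellmann-Feynman formula and translation invariance give
\begin{equation}\label{HF}
\partial_\nu\log t(z_1)=N\Psi(1)=N(\alpha_++\alpha_-)=O(\Delta^{-1/2}).
\end{equation}
By \eqref{expansion}, $\log|t(z_1)|=-\pi\delta(E+p)+O(\delta^2)+o(1)$, and $p$ does not depend on $\nu$. Integrating \eqref{HF} proves (a).

For (b), let $z_2=\ii/\delta N$. From $\Psi(z_1)=0$, we get $N\alpha_+=O(\delta^2)+o(1)$. Evaluating at $z_2$ gives
\begin{equation}\label{alphaminus}
\delta N\alpha_-=\frac\pi2\,\frac{\av{\psi,\sS(z_1)\sS(z_2)\psi}}{t(z_1)t(z_2)}+O(\delta^3)+o(1).
\end{equation}

\emph{Step 2: intermediate states.} Let $\psi'$ be a joint eigenvector with $Q=q$ such that $\lambda'>2R$ or $t'(1)\ne t(1)$, where primes label its eigenvalues. We claim that $|t'(\ii y)-t(\ii y)|\ge c(R)$ for some $y\in2^{\mathbb Z}$ with $\av y\le N$. If $\lambda'$ exceeds a small multiple of $N$, or if $\varsigma'\ne\varsigma$, then $y=1$ works by Lemma~\ref{Lem:eig}. Otherwise, either $E'-E\ge\lambda'/2$ or $p'-p$ is a non-zero integer. With $R'=\max(\lambda',R)$, this gives $|E'^\pm-E^\pm|\ge c(R)R'$ for one of the signs. Then \eqref{expansion} proves the claim, with $y^{\pm1}$ a small multiple of $N/R'$.

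Sort these eigenvectors into $O(\log N)$ classes according to $y$, with projections $\Pi^y$. Lemma~\ref{Lem:chiral} gives $\|\Pi^y\sS(z_2)\psi\|\le C(\delta N)^{-\nu}$ if $y\ge1$, and $\|\Pi^y\sS(z_1)^*\psi\|\le C(\delta N)^{-\nu}$ if $y<1$. Between states of equal momentum, $\sS$ may be replaced by $\bar\sS$. Since $\|\sS\|\le2$, we conclude that
\begin{equation}\label{inter}
\av{\psi,\sS(z_1)\sS(z_2)\psi}=\av{\psi,\bar\sS(z_1)\Pi_{2R}\,\bar\sS(z_2)\psi}+o(1).
\end{equation}

\emph{Step 3: evaluation.} The $\varphi$-derivative of $\st(x)\st(-x)=\st(-x)\st(x)$ is $O(\omega(x))$, because it is a translation average of diagonal entries of $M^{(3)}$ with bounded coefficients. So Lemma~\ref{Lem:odd} applies to $\frac12(\st^{-1}\bar\sS+\bar\sS\st^{-1})$, compressed to the range of $\Pi_{2R}$. By \eqref{charges} and \eqref{latcomm}, its value and derivative at $1$ are $2Q/N$ and $2\sj_0/N$. After this compression, therefore,
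\[
\varsigma\,\bar\sS(z_1)=\ii\delta(Q+\sj_0)+O(\delta^2)+o(1),\qquad\varsigma\,\bar\sS(z_2)=-\ii\delta(Q-\sj_0)+O(\delta^2)+o(1).
\]
With \eqref{HF}--\eqref{inter}, this gives $\partial_\nu\log t(z_1)=\frac{\pi\delta}2(q^2-\|\Pi_{2R}\,\sj_0\psi\|^2)+O(\delta^2)+o(1)$. Integrate, divide by $\pi\delta$, and let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{The spectrum}

Fix $q$. Let $E_1(\nu,\varphi)\le E_2(\nu,\varphi)\le\dots$ be the limits along the ultrafilter, possibly infinite, of the eigenvalues of $\sH_0$ with $Q=q$. By Lemma~\ref{Lem:nu}(a), they are continuous in $\nu\in[0,\frac12]$, and they are unchanged if $\nu$ is replaced by a sequence converging to it.

At $\nu=\frac12$, the chain consists of $N/2+q$ free fermions with dispersion $-\cos k$ \cite{LSM}. Expanding at the two Fermi points shows that the $E_i$ are then the numbers
\begin{equation}\label{parabolas}
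\frac{q^2}{4K}+K(w+\varphi)^2+|\lambda_+|+|\lambda_-|-\frac1{12},\qquad w\in\mathbb Z,\quad\lambda_\pm\text{ partitions},
\end{equation}
with $K=1$. We show that \eqref{parabolas} holds for all $\nu$, with $K$ as in \eqref{constants}.

By Lemma~\ref{Lem:nu}(b) and \eqref{dia}, $E_i+C_0+q^2$ changes by at most a factor two over any interval of a fixed small length in $(0,\frac12)$. By continuity, it is comparable on $[0,\frac12]$ to its value at $\frac12$. So the $E_i$ are finite and tend to infinity with $i$.

For $\nu<\frac12$, the operators $\sH_0$, $\sj_0$, and $k$ can now be diagonalized together. By \eqref{flow}, the $E_i(\nu,\varphi)$ are the values of a locally finite multiset $\cP(\nu)$ of polynomials $P(\varphi)$ of degree at most two, and the corresponding eigenvalues of $\sj_0$ and $k$ are $P'(\varphi)$ and $P''/2$. Such a multiset is determined by its values, since distinct members agree at no more than two points. As the operators $\Lambda$ for different twists are comparable, a bound on $P(0)$ bounds all coefficients of $P$. Hence $\cP(\nu)$ is continuous on $[0,\frac12]$.

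Let $P\in\cP(\nu_0)$ have multiplicity $m$, with $0<\nu_0<\frac12$. Choose three values of $\varphi$ at which $P$ differs from all other members. For $\nu$ near $\nu_0$, exactly $m$ members $P_\nu$ of $\cP(\nu)$ are near $P$, and they account for all eigenvalues near $P(\varphi)$. On the corresponding lattice eigenvectors, $\|\Pi_{2R}\,\sj_0\psi\|^2$ is close to $P'(\varphi)^2$ in the limit. This holds uniformly for $\nu$ near $\nu_0$, because Lemma~\ref{Lem:currents} allows arbitrary sequences $\nu_N$. Lemma~\ref{Lem:nu}(b) at the three values of $\varphi$ now gives
\[
P_\nu=P+(\nu-\nu_0)V(P)+o(\nu-\nu_0),\qquad V(P)=\tfrac12\bigl(P'^2-q^2\bigr),
\]
for each of the $m$ members.

Here $V$ is a smooth vector field on the space of quadratic polynomials. If $F(\nu,P)$ is smooth, has small support in $P$, and is constant along the local flow of $V$, it follows that $\sum_{P\in\cP(\nu)}F(\nu,P)$ has zero derivative. So multiplicities are constant along integral curves of $V$. By \eqref{dia}, members of $\cP(\nu)$ satisfy $P'^2\le C(P+C_0)$, so their integral curves stay bounded and extend to $[0,\frac12]$. By continuity, $\cP(\nu)$ is the image of $\cP(\frac12)$ under the flow. Since $\partial_\nu K=2K^2$, the polynomials \eqref{parabolas} are integral curves. This proves \eqref{parabolas} for $0\le\nu\le\frac12$.

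In particular, $k=K$. By \eqref{formstw}, only finitely many $q$ occur at bounded energy. The joint eigenspace $Q=q$, $\sj_0=2K(w+\varphi)$ has a lowest vector $\Omega$, unique up to a factor, which is annihilated by the $J_n^\pm$ with $n>0$. Comparing multiplicities with \eqref{parabolas}, the Fock module generated by $\Omega$ is the whole eigenspace. For $\varphi=0$, this identifies $\cH$ and $\cD$ with the spaces of Sect.~\ref{Sec:Pre}, with $\rho_n=J_n^++J_{-n}^-$ and $\sH_0=L_0^++L_0^--\frac1{12}$.

\subsection{The energy density}

Let $n>0$ and $Y=\sH_n-L_n^+-L_{-n}^-$. It remains to show that $Y=0$; negative $n$ follow by taking adjoints.

By \eqref{flow}, $Y$ does not depend on $\varphi$. It commutes with all $\rho_m$ by \eqref{limcomm}, and it has degrees $\pm n$. For generic $\varphi$, the energies \eqref{parabolas} for different $w$ do not differ by integers, so $Y$ preserves each Fock module. The vector $Y\Omega$ has energy higher by $n$ and momentum lower by $n$ than $\Omega$. It is therefore $\pi(J^-_{-1},\dots,J^-_{-n})\Omega=\pi(\rho_1,\dots,\rho_n)\Omega$ for a polynomial $\pi$ of weight $n$. Since polynomials in the $\rho_m$ generate the module from $\Omega$, we get $Y=\pi(\rho_1,\dots,\rho_n)$ on it. A non-linear $\pi$ would produce degrees strictly between $-n$ and $n$. Hence $Y=a\rho_n$ on the module, for a number $a$.

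Complex conjugation in the $S^z$ basis, combined with the reflection $j\mapsto-j$, is antiunitary and commutes with all $\sH_m$ and $\rho_m$. So $a$ is real. The last relation in \eqref{limcomm} now reads $\sP=L_0^+-L_0^-+a\,\sj_0$. When the twist is increased by $\chi$, $\sP$ increases by $\chi Q$, by \eqref{charges}. So does $L_0^+-L_0^-$, while $\sj_0$ increases by $2K\chi$. Therefore $a=0$. Summing the Fourier series of $f$ and $g$ completes the proof. \qed

\end{document}
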